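\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[sc]{mathpazo}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=purple]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\IMP}{\mathrm{IMP}}
\newcommand{\Sol}{\mathsf{Sol}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\I}{\mathtt{I}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\zQ}{\mathbb Q}
\newcommand{\zZ}{\mathbb Z}
\newcommand{\zF}{\mathbb F}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bs}{\mathbf s}
\newcommand{\grlex}{\textsf{grlex}}

\title{CSP-based Ideal Membership via Cyclic Polymorphisms}
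\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns the Ideal Membership Problem for ideals that encode Constraint Satisfaction Problems. The problem $\IMP_d(\Gamma)$ asks whether a polynomial of degree at most $d$ vanishes on all solutions of an instance of $\CSP(\Gamma)$. Bulatov and Rafiey [STOC'22] proved that it is solvable in polynomial time, and that a $d$-truncated Gr\"obner basis can be constructed, when $\Gamma$ has a dual-discriminator, semilattice, or affine polymorphism. Each case has so far needed its own argument.

We give one short proof for all three. The algorithm solves a linear system built from the projections of the solution set onto $2d$ variables. It is correct because an idempotent cyclic operation of prime arity $p$ remains idempotent when extended to linear combinations of tuples modulo $p$. Combined with known results on the CSP, the same proof classifies all finite constraint languages: either $\IMP_d(\Gamma)$ is polynomial time for every $d$, or it is \textbf{coNP}-complete for some $d$.
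\end{abstract}

\section{Introduction}

\paragraph{The Ideal Membership Problem.}
Whether a polynomial lies in the ideal generated by other given polynomials is the basic algorithmic question about ideals. It is known as the Ideal Membership Problem (IMP), and proof systems such as Nullstellensatz and Polynomial Calculus are ways of certifying a positive answer. For the ideals that encode combinatorial problems, membership has a concrete meaning: the polynomial must vanish on a finite, but possibly exponentially large, set of solutions.

\paragraph{IMP and CSP.}
Fix a set $\Gamma$ of relations on a finite set $D$. An instance $\cP$ of the Constraint Satisfaction Problem $\CSP(\Gamma)$ determines the ideal $\I(\cP)$ of polynomials that vanish on its solutions. In $\IMP_d(\Gamma)$ the input consists of $\cP$ and a polynomial $f$ of degree at most $d$, and we ask whether $f\in\I(\cP)$. In the variant $\chi\IMP_d(\Gamma)$ we receive several such polynomials and look for their linear combinations that lie in $\I(\cP)$. The following question goes back to Mastrolilli~\cite{Mas} and to Bulatov and Rafiey~\cite{BR}.

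\begin{problem}\label{prob:main}
Describe the languages $\Gamma$ such that $\IMP_d(\Gamma)$ has a polynomial time algorithm for every $d$.
\end{problem}

The Boolean case was settled by Mastrolilli~\cite{Mas} and Bharathi and Mastrolilli~\cite{BhM}. For larger domains, the main tractability theorem of~\cite{BR} gives three sufficient conditions in terms of polymorphisms, and proves them separately. For the dual discriminator it classifies the binary constraints, eliminates the permutation constraints, and verifies Buchberger's criterion case by case. For semilattices it reduces the problem, through pp-interpretations, to the Boolean theorem of~\cite{Mas}. For linear equations modulo a prime it moves the instance to roots of unity. Gr\"obner bases of the original ideals are then recovered by repeating these reductions for $\chi\IMP$.

Later work also treats one kind of polymorphism at a time. A direct treatment of the dual discriminator appears in~\cite{BhM}, and the affine case is extended to all finite Abelian groups in~\cite{BRab}. Bortolotti, Mastrolilli, and Vargas~\cite{BMV} handle semilattices and the dual discriminator inside Polynomial Calculus, which gives a stronger kind of certificate. Recently Bortolotti and Mastrolilli~\cite{BoM} added medians of chains and certain majority operations on three elements. To our knowledge, Problem~\ref{prob:main} has remained open even for $|D|=3$.

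\subsubsection*{Our contribution}

\paragraph{Sufficient conditions for tractability.}
We give a new proof of the theorem of Bulatov and Rafiey, including its statements on $\chi\IMP$ and Gr\"obner bases \cite[Sections 5 and 6]{BR} and its extension to Abelian groups~\cite{BRab}.

\begin{theorem}\label{the:main}
Let $\Gamma$ be a finite or infinite constraint language on $D$ that has one of the following polymorphisms:
\begin{enumerate}
\item the dual discriminator;
\item a semilattice operation;
\item the affine operation $x-y+z$ of an Abelian group on $D$, for instance the integers modulo a prime.
\end{enumerate}
Then, for every $d$, the problems $\IMP_d(\Gamma)$ and $\chi\IMP_d(\Gamma)$ are solvable in polynomial time. Moreover, the $d$-truncated reduced Gr\"obner basis of $\I(\cP)$ in the \grlex\ order, and a proof of membership from this basis for any $f\in\I(\cP)$ of degree at most $d$, can be found in polynomial time.
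\end{theorem}

For an instance with $n$ variables, the running time is $n^{O(d)}$ times a fixed polynomial in the input size.

\paragraph{The method.}
Give the solutions of $\cP$ arbitrary weights. The weighted sum of the values of $f$ depends only on the marginals of these weights on sets of at most $d$ variables. Our algorithm therefore tests $f$ against all families of \emph{locally consistent} marginals, which form the solution space of a small linear system. We show that modulo a large prime every such integer family comes from actual weights on solutions. So if $f$ vanishes on all solutions, the result of the test is an integer divisible by arbitrarily large primes, and hence is zero.

This argument occupies Section~\ref{sec:local} and uses nothing beyond Fermat's little theorem. The three polymorphisms enter it through one explicit formula each. No structural description of the constraints, reduction between languages, or $S$-polynomial is needed. The only substantial outside result in the proof of Theorem~\ref{the:main} is the classical tractability of the three CSPs themselves.

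\paragraph{A dichotomy.}
Let $\Gamma^*$ be $\Gamma$ together with all one-element unary relations. Bulatov and Rafiey~\cite{BR} suggested that $\IMP_d(\Gamma)$ might be tractable whenever $\CSP(\Gamma^*)$ is. Our argument, together with the cyclic term theorem and the CSP dichotomy theorem, confirms this and answers Problem~\ref{prob:main} for finite languages.

\begin{theorem}\label{the:dichotomy}
Let $\Gamma$ be a finite constraint language on $D$. If $\Gamma$ has an idempotent cyclic polymorphism, then all the conclusions of Theorem~\ref{the:main} hold. Otherwise $\IMP_{|D|(|D|-1)}(\Gamma)$ is \textbf{coNP}-complete.
\end{theorem}

The hardness half is due to~\cite{BR}. The proof of Theorem~\ref{the:main} does not depend on Theorem~\ref{the:dichotomy} or on the deep results cited for it.

\paragraph{Related techniques.}
Our linear system consists of the marginal equations of Sherali and Adams~\cite{SA}, without nonnegativity or normalization. Brown-Cohen and Raghavendra~\cite{BCR} apply cyclic polymorphisms to independent samples from a probability distribution; we use the same operation with weights modulo $p$. The orbit count in Lemma~\ref{lem:extension} is the familiar one from the necklace proof of Fermat's little theorem, and the induction in Lemma~\ref{lem:gluing} is modelled on the Chinese Remainder Theorem. Obtaining a Gr\"obner basis from linear functionals by elimination is standard~\cite{MMM}. We are not aware of an earlier occurrence of Lemma~\ref{lem:gluing} or Theorem~\ref{the:local}.

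\section{Preliminaries}

\subsection{Constraints and polymorphisms}

The domain $D$ is a fixed finite set of rationals, such as $\{0,\dots,|D|-1\}$, and $[n]=\{1,\dots,n\}$. A \emph{constraint language} $\Gamma$ is a set of relations on $D$. An instance $\cP$ of $\CSP(\Gamma)$ has variables $X=\{x_1,\dots,x_n\}$ and a list of constraints. Each constraint requires a tuple of variables to belong to a relation from $\Gamma$, which is given by listing its tuples. We write $\Sol(\cP)\subseteq D^n$ for the set of solutions. For $S\subseteq[n]$, the restriction of a tuple $\ba$ to the coordinates in $S$ is $\pr_S\ba$, and $\pr_SR=\{\pr_S\ba\mid\ba\in R\}$.

An operation on $D$ is a \emph{polymorphism} of $\Gamma$ if, applied coordinatewise, it preserves every relation of $\Gamma$. It then preserves $\Sol(\cP)$ as well. An operation $c$ of arity $k\ge2$ is \emph{idempotent} if $c(y,\dots,y)=y$, and \emph{cyclic} if $c(y_1,\dots,y_k)=c(y_2,\dots,y_k,y_1)$. A \emph{semilattice} operation is a binary operation that is idempotent, commutative, and associative. The \emph{dual discriminator} $\nabla(x,y,z)$ equals $y$ if $y=z$, and $x$ otherwise.

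The three operations in Theorem~\ref{the:main} are idempotent, so they preserve one-element relations. The classical algorithms for semilattice, majority, and affine constraints therefore apply to $\Gamma^*$.

\begin{theorem}[\cite{JCG}; see also \cite{BD} for the affine case]\label{the:classical}
If $\Gamma$ has one of the polymorphisms listed in Theorem~\ref{the:main}, then $\CSP(\Gamma^*)$ is solvable in polynomial time.
\end{theorem}

\subsection{Ideals and Gr\"obner bases}

Let $\zF$ be $\zQ$, $\mathbb R$, or $\mathbb C$; inputs to algorithms have rational coefficients. The ideal $\I(\cP)\subseteq\zF[X]$ is generated by the domain polynomials $\prod_{a\in D}(x_i-a)$ and by one polynomial for each constraint, whose zeroes in $D^n$ are the assignments satisfying that constraint. Modulo the domain polynomials, $\zF[X]$ is the ring of all functions $D^n\to\zF$. An ideal of this ring consists of all functions that vanish on its common zeroes. Hence
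\[
\I(\cP)=\{f\in\zF[X]\mid f(\ba)=0\text{ for all }\ba\in\Sol(\cP)\}.
\]
We write $\zF[X]_d$ and $\I(\cP)_d$ for the polynomials of degree at most $d$ in $\zF[X]$ and $\I(\cP)$. To solve $\chi\IMP_d(\Gamma)$ on input $\cP$ and $g_1,\dots,g_\ell\in\zQ[X]_d$ means to find a basis of the space of all vectors $(t_1,\dots,t_\ell)$ with $\sum_it_ig_i\in\I(\cP)$. This covers both the decision and the search version.

The \grlex\ order compares monomials first by degree and then lexicographically. Call a monomial \emph{leading} if it is the largest monomial of some nonzero member of $\I(\cP)$. The \emph{reduced Gr\"obner basis} has one element for each leading monomial $q$ that is minimal under divisibility: the unique member of $\I(\cP)$ that equals $q$ plus a linear combination of non-leading monomials \cite[Chapter 2]{CLO}. Its elements of degree at most $d$ form the \emph{$d$-truncated} basis.

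\section{A local test for ideal membership}\label{sec:local}

Throughout this section we fix $d$ and a relation $R\subseteq D^n$.

\subsection{The local system}

A \emph{weighting} of a set $Q\subseteq D^S$ is a function $u$ on $D^S$ that is zero outside $Q$. Its values will be rationals or residues modulo a prime, with no condition on their signs or their sum. For $T\subseteq S$, the \emph{marginal} of $u$ on $T$ is the weighting of $\pr_TQ$ given by
\[
(\pr_Tu)(\bb)=\sum_{\ba\,:\;\pr_T\ba=\bb}u(\ba).
\]
Taking marginals is linear, and a marginal of a marginal of $u$ is a marginal of $u$.

\begin{definition}
A solution of the \emph{local system} $\cL_d(R)$ is a family $\mu$ of weightings $\mu_S$ of $\pr_SR$, one for each $S\subseteq[n]$ with $|S|\le2d$, such that
\[
\pr_T\mu_S=\mu_T\qquad\text{whenever }T\subseteq S.
\]
\end{definition}

This is a homogeneous linear system with coefficients $0,\pm1$ in the unknowns $\mu_S(\bb)$, $\bb\in\pr_SR$. Write $f\in\zQ[X]_d$ as $f=\sum_{|S|\le d}f_S$, where $f_S$ collects the terms whose set of variables is exactly $\{x_i\mid i\in S\}$, and put
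\[
\langle\mu,f\rangle=\sum_{|S|\le d}\ \sum_{\bb\in D^S}\mu_S(\bb)f_S(\bb).
\]
If $u$ is a weighting of $R$ with $\pr_Su=\mu_S$ for all $|S|\le d$, then exchanging the order of summation gives
\begin{equation}\label{eq:pairing}
\langle\mu,f\rangle=\sum_{\ba\in R}u(\ba)f(\ba).
\end{equation}

\begin{definition}
Let $p$ be a prime. The relation $R$ is \emph{$p$-closed} if there are idempotent cyclic $p$-ary operations $c_1,\dots,c_n$ on $D$ such that $R$ is preserved by the operation $c$ on $D^n$ that acts as $c_i$ in coordinate $i$.
\end{definition}

\begin{theorem}\label{the:local}
Suppose that $R$ is $p$-closed for infinitely many primes $p$. Then $f\in\zQ[X]_d$ vanishes on $R$ if and only if $\langle\mu,f\rangle=0$ for every rational solution $\mu$ of $\cL_d(R)$.
\end{theorem}

\subsection{Cyclic operations modulo $p$}

Let $R$ be $p$-closed. The operation $c$ acts coordinatewise on every $D^S$, and is idempotent and cyclic there. We extend it to weightings $u_1,\dots,u_p\colon D^S\to\zZ_p$ by
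\[
c(u_1,\dots,u_p)(\ba)=\sum_{c(\ba^1,\dots,\ba^p)=\ba}u_1(\ba^1)\cdots u_p(\ba^p).
\]
The result is zero if one of the $u_j$ is zero. Since $c$ preserves $R$, the result is a weighting of $R$ if all the $u_j$ are.

\begin{lemma}\label{lem:extension}
For weightings with values in $\zZ_p$,
\begin{itemize}
\item[(a)] $\pr_T\,c(u_1,\dots,u_p)=c(\pr_Tu_1,\dots,\pr_Tu_p)$;
\item[(b)] $c(u,\dots,u)=u$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) At $\bb\in D^T$, both sides equal the sum of $u_1(\ba^1)\cdots u_p(\ba^p)$ over all sequences $(\ba^1,\dots,\ba^p)$ with $c(\pr_T\ba^1,\dots,\pr_T\ba^p)=\bb$.

(b) Cyclic shifts permute the sequences with $c(\ba^1,\dots,\ba^p)=\ba$ and do not change the product $u(\ba^1)\cdots u(\ba^p)$. As $p$ is prime, the orbit of a nonconstant sequence has size $p$, so it contributes zero to the sum. By idempotence the only constant sequence in the sum is $(\ba,\dots,\ba)$. It contributes $u(\ba)^p=u(\ba)$.
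\end{proof}

Let $S_1,\dots,S_m$ be the subsets of $[n]$ of size at most $d$.

\begin{lemma}\label{lem:gluing}
Let $R$ be $p$-closed for a prime $p\ge m$, and let $\mu$ be a solution of $\cL_d(R)$ over $\zZ_p$. Then there is a weighting $u$ of $R$ over $\zZ_p$ such that $\pr_{S_i}u=\mu_{S_i}$ for all $i\in[m]$.
\end{lemma}

\begin{proof}
Starting from $u=0$, we correct the marginals one at a time. Suppose that $\pr_{S_i}u=\mu_{S_i}$ for all $i<k$.

For each $i\le k$ we have $|S_i\cup S_k|\le 2d$. Move the weight that $\mu_{S_i\cup S_k}$ gives to each tuple of $\pr_{S_i\cup S_k}R$ onto one extension of that tuple in $R$. This produces a weighting $w_i$ of $R$ whose marginal on $S_i\cup S_k$ is $\mu_{S_i\cup S_k}$, and therefore
\[
\pr_{S_i}w_i=\mu_{S_i},\qquad \pr_{S_k}w_i=\mu_{S_k}.
\]
Set $w_i=w_k$ for $k<i\le p$, and consider the weighting of $R$
\[
v=c(w_1-u,\;\dots,\;w_p-u).
\]
We compute its marginals by Lemma~\ref{lem:extension}(a). For $i<k$, the $i$-th argument has zero marginal on $S_i$, so $\pr_{S_i}v=0$. On $S_k$, all the arguments have the same marginal $\mu_{S_k}-\pr_{S_k}u$, so Lemma~\ref{lem:extension}(b) gives $\pr_{S_k}v=\mu_{S_k}-\pr_{S_k}u$. Thus $u+v$ has the required marginals on $S_1,\dots,S_k$.
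\end{proof}

\subsection{Correctness of the test}

\begin{proof}[Proof of Theorem~\ref{the:local}]
Suppose that $\langle\mu,f\rangle=0$ for every solution $\mu$, and let $\ba\in R$. The marginals of the unit weight at $\ba$ form a solution, so $f(\ba)=0$ by \eqref{eq:pairing}.

Conversely, let $f$ vanish on $R$ and let $\mu$ be a rational solution. After scaling $\mu$ and $f$, we may assume that all the values $\mu_S(\bb)$ and $f_S(\bb)$ are integers. Choose a prime $p>\max\{m,|\langle\mu,f\rangle|\}$ for which $R$ is $p$-closed, and apply Lemma~\ref{lem:gluing} to $\mu$ reduced modulo $p$. For the resulting weighting $u$, identity \eqref{eq:pairing} holds in $\zZ_p$:
\[
\langle\mu,f\rangle\equiv\sum_{\ba\in R}u(\ba)f(\ba)=0\pmod p.
\]
Since $|\langle\mu,f\rangle|<p$, we conclude that $\langle\mu,f\rangle=0$.
\end{proof}

\begin{example}
The closure assumption cannot be dropped. Let $R=\{(1,0,0),(0,1,0),(0,0,1)\}$ and $f=x_1+x_2+x_3-1$. The marginals $\mu$ of the unit weight at $(0,0,0)$ solve $\cL_1(R)$, yet $\langle\mu,f\rangle=-1$.

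Nor can $2d$ be lowered. Let $R\subseteq\{0,1\}^{2d}$ consist of the tuples with an even number of ones; it has an affine polymorphism. Every projection of $R$ onto fewer than $2d$ coordinates is full. However, $\prod_{i\le d}(1-2x_i)-\prod_{i>d}(1-2x_i)$ vanishes on $R$ and at no other point of $\{0,1\}^{2d}$.
\end{example}

\section{Sufficient conditions for tractability}

\subsection{Solving the IMP and constructing Gr\"obner bases}

The following algorithm uses neither the primes nor the cyclic operations. They are needed only for its correctness.

\begin{proposition}\label{pro:algorithm}
Suppose that $\CSP(\Gamma^*)$ is solvable in polynomial time and that, for every instance $\cP$ of $\CSP(\Gamma)$, the relation $\Sol(\cP)$ is $p$-closed for infinitely many primes $p$. Then all the conclusions of Theorem~\ref{the:main} hold for $\Gamma$.
\end{proposition}

\begin{proof}
Let $R=\Sol(\cP)$. To decide whether $\bb\in\pr_SR$, add the constraints $x_i=b_i$, $i\in S$, to $\cP$ and solve the resulting instance of $\CSP(\Gamma^*)$. After at most $(n|D|+1)^{2d}$ such calls we can write down $\cL_d(R)$. Gaussian elimination, which takes polynomial time in the bit model \cite[Chapter 3]{Sch}, yields a basis $\mu^1,\dots,\mu^r$ of its rational solutions. By Theorem~\ref{the:local},
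\begin{equation}\label{eq:kernel}
\I(\cP)_d=\{f\in\zF[X]_d\mid\langle\mu^1,f\rangle=\dots=\langle\mu^r,f\rangle=0\}
\end{equation}
for $\zF=\zQ$. Both sides are defined by rational linear equations on the coefficients of $f$, so \eqref{eq:kernel} also holds over $\mathbb R$ and $\mathbb C$. Evaluating the equations in \eqref{eq:kernel} solves $\IMP_d(\Gamma)$. Substituting $f=\sum_it_ig_i$ and solving for the $t_i$ solves $\chi\IMP_d(\Gamma)$.

Next, compute from \eqref{eq:kernel} a basis of $\I(\cP)_d$ in reduced row echelon form, with columns indexed by the monomials in decreasing \grlex\ order. A polynomial whose largest monomial has degree at most $d$ has degree at most $d$ itself. So the pivots are exactly the leading monomials of degree at most $d$, and each row is its pivot plus a combination of non-leading monomials. The rows whose pivots are minimal under divisibility thus form the $d$-truncated reduced Gr\"obner basis $G$.

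Finally, consider the products of degree at most $d$ of a monomial and an element of $G$. Every pivot is the largest monomial of such a product, so these products span $\I(\cP)_d$. For $f\in\I(\cP)_d$, one more linear system therefore gives a proof $f=\sum_{g\in G}h_gg$ with $\deg(h_gg)\le d$. All the systems involved have $n^{O(d)}$ unknowns.
\end{proof}

\subsection{The three polymorphisms}

\begin{proof}[Proof of Theorem~\ref{the:main}]
By Theorem~\ref{the:classical} and Proposition~\ref{pro:algorithm}, it suffices to show that $R=\Sol(\cP)$ is $p$-closed for every prime $p>|D|$. If $R$ is empty, take $c_i=\min$. Otherwise fix $\bs\in R$.

\emph{Semilattice.} If $\wedge$ is a semilattice polymorphism, take $c_i(y_1,\dots,y_p)=y_1\wedge\dots\wedge y_p$.

\emph{Dual discriminator.} The binary operation $(\ba,\bb)\mapsto\nabla(\bs,\ba,\bb)$ preserves $R$. In coordinate $i$ it acts as $y\wedge_iz=\nabla(s_i,y,z)$, which is $y$ if $y=z$ and $s_i$ otherwise. This is a semilattice operation, namely the meet of the order in which $s_i$ is the least element and all other elements are incomparable. Take $c_i(y_1,\dots,y_p)=y_1\wedge_i\dots\wedge_iy_p$.

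\emph{Affine operation.} Choose an integer $r$ with $rp\equiv1\pmod{|D|}$, and take $c_i(y_1,\dots,y_p)=r(y_1+\dots+y_p)$, computed in the group. This operation is cyclic and idempotent. Since $\ba-\bs+\bb\in R$ for all $\ba,\bb\in R$, the finite set $R-\bs$ is closed under addition, and so is a subgroup. Hence $c(\ba^1,\dots,\ba^p)=\bs+r\sum_j(\ba^j-\bs)\in R$ for all $\ba^1,\dots,\ba^p\in R$.
\end{proof}

\subsection{Arbitrary finite languages}

For Theorem~\ref{the:dichotomy} we need two published results. The first is the cyclic term theorem, applied to the algebra of idempotent polymorphisms of $\Gamma$. The second is the CSP dichotomy theorem, in the cyclic formulation that~\cite{BK} provides.

\begin{theorem}[\cite{BK}]\label{the:BK}
If $\Gamma$ has an idempotent cyclic polymorphism, then it has one of arity $p$ for every prime $p>|D|$.
\end{theorem}

\begin{theorem}[\cite{BJK,Bul,Zhuk}]\label{the:BZ}
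Let $\Gamma$ be finite. If $\Gamma$ has an idempotent cyclic polymorphism, then $\CSP(\Gamma^*)$ is solvable in polynomial time. Otherwise $\CSP(\Gamma^*)$ is \textbf{NP}-complete.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{the:dichotomy}]
If $\Gamma$ has an idempotent cyclic polymorphism, then Theorems~\ref{the:BK} and~\ref{the:BZ} supply the two hypotheses of Proposition~\ref{pro:algorithm}.

Otherwise $\CSP(\Gamma^*)$ is \textbf{NP}-complete, and we recall the reduction from~\cite{BR}. Take an instance of $\CSP(\Gamma^*)$. We may assume that no variable is pinned to two different values, as such an instance is plainly unsatisfiable. For each $a\in D$, add a new variable $y_a$ and identify with it all variables pinned to $a$. Delete the pinning constraints to obtain an instance $\cP$ of $\CSP(\Gamma)$. The polynomial
\[
f=\prod_{a\in D}\ \prod_{b\in D\setminus\{a\}}(y_a-b)
\]
has degree $|D|(|D|-1)$, and is nonzero on an assignment exactly when $y_a=a$ for all $a$. So $f\in\I(\cP)$ if and only if the original instance is unsatisfiable. The problem is in \textbf{coNP} because a solution of $\cP$ on which the input polynomial is nonzero certifies non-membership.
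\end{proof}

\section{Conclusion and future work}

For a fixed finite language, ideal membership in every fixed degree is tractable exactly when the CSP with constants is. Once the projections of the solution set onto $2d$ variables are known, the rest is linear algebra.

Two questions lie outside this approach. The first is the complexity of the IMP when the degree of the input polynomial is unbounded, where the local system becomes exponentially large. The second concerns the form of the certificates. As in~\cite{BR}, our membership proofs start from the truncated Gr\"obner basis and not from the original generators. It would be interesting to know whether Lemma~\ref{lem:gluing} can help to extend the Polynomial Calculus derivations of~\cite{BMV,BoM} to further languages.

\end{document}
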